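\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[T1]{fontenc}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\KK}{\mathcal{K}}
\newcommand{\CC}{\mathcal{C}}
\newcommand{\Aa}{\mathcal{A}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\eps}{\varepsilon}
\newcommand{\ket}[1]{|#1\rangle}
\newcommand{\bra}[1]{\langle #1|}

\title{Optimal quantum estimation of partition functions\\ by space-time least squares}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We give a quantum algorithm which estimates a partition function to relative error $\eps$ with
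$\OO(\eps^{-1}\sqrt{q\log(1+h/q)/\delta})$ steps of a temperature-controlled quantum walk.
Here $q$ bounds the free energy, $h$ bounds the energy, and $\delta$ is a lower bound for the spectral gap.
This is a full quadratic speed-up over classical annealing; the best previous exponent of $q$ was $3/4$.
The analysis rests on the space-time least-squares functional of a heat equation in first-order form.
As a consequence, (i) a single pass along a fixed cooling schedule suffices,
(ii) the inverse gap can be replaced by the autocorrelation time of the energy,
(iii) no logarithmic factors are lost.
A matching lower bound shows that the cost is optimal in the black-box model, including the logarithm.
We close with applications to approximate counting and to the Ising model.

\bigskip
\noindent
{\em Key words}: Partition functions, quantum walks, simulated annealing, space-time least squares.\\
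\noindent
{\em AMS Subject Classification}: 68Q12, 68Q17, 65C40, 82B20.
\end{abstract}

\section{Introduction}
Simulated annealing is the standard route from sampling to counting.
Given a probability measure $\mu$ on a finite set $\Omega$ and an energy $H:\Omega\to[0,h]$, one considers
\begin{align*}
  Z(\beta) := \sum_{x\in\Omega}\mu(x)e^{-\beta H(x)},\qquad
  \pi_\beta := \frac{\mu\, e^{-\beta H}}{Z(\beta)},\qquad 0\le\beta\le1 .
\end{align*}
The task is to compute the free energy $F:=-\log Z(1)$ up to an additive error $\eps$, given a bound $F\le q$.
In counting problems, $q$ is of order $\log\#\Omega$.
The available tool is a family of Markov chains $P_\beta$, reversible with respect to $\pi_\beta$, with spectral gap at least $\delta$.
Classical algorithms write $Z(1)$ as a product of $L$ ratios $Z(\beta_{k+1})/Z(\beta_k)$ and estimate each of them by sampling.
An adaptive choice of the temperatures gives $L=\widetilde\OO(\sqrt q)$ and a total of $\widetilde\OO(q/(\delta\eps^2))$ steps,
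cf.~\cite{SVV}, see also~\cite{Kolmogorov}. Here $\widetilde\OO$ hides logarithmic factors.

It is natural to ask whether a quantum computer can achieve the square root of this cost.
Several works have dealt with this question.
Quantum walks~\cite{Szegedy} and amplitude estimation~\cite{BHMT} give the square root in $\delta$ and $\eps$ once a schedule is known,
cf.~\cite{WCNA,Montanaro}.
In~\cite{HarrowWei,AHNTW} the schedule is computed on the quantum computer as well, and the cost is $\widetilde\OO(q/(\eps\sqrt\delta))$.
This is still linear in $q$.
The first sublinear bound, $\widetilde\OO(q^{3/4}/(\eps\sqrt\delta))$, is due to Cornelissen and Hamoudi~\cite{CH}.
They use nearly unbiased estimators, so that each ratio is needed only to precision $\eps/\sqrt L$.
The resulting cost $L^{3/2}/\eps$ reflects the fact that the ratios are measured one at a time.
Recently, transducers were brought to bear on annealing in~\cite{CAG}.
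As noted in Section~5 of that work, the quadratic speed-up again concerns the individual stages and not their number.
To the best of our knowledge, it has remained open whether the exponent $1/2$ can be reached.
The only quantum lower bound we are aware of is of order $1/\eps$, cf.~\cite{ChenNannicini}.

In this work we show that the number of quantum walk steps which is sufficient, and in the black-box model necessary, is of order
\begin{align}\label{eq:main}
  \frac1\eps\sqrt{\frac{q\,\ell}{\delta}},\qquad \ell:=\log(1+h/q).
\end{align}
We do not split $Z(1)$ into ratios. Instead, we treat all temperatures at once, following an idea from the numerical analysis of parabolic equations.
F\"uhrer and Karkulik~\cite{FK} write the heat equation as a first-order system for the solution and its flux.
They prove that the space-time $L^2$ residual of this system, a functional proposed in~\cite{BochevG}, controls the error of any trial pair.
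The flux variable takes the place of a norm of negative order.
We use a time-discrete version of their functional,
\begin{align*}
  j(v,\psi) = \int_0^1 \eta^{-2}\,|\partial_t v + D_t^*\psi|^2 + \kappa^{-1}\,|\psi-\kappa D_t v|^2\,dt,
\end{align*}
where $D_t$ is the gradient of the Markov chain used at time $t$, $\kappa$ is a diffusivity, and $\eta$ is a small constant.
We show that $j$ also controls the error with which a certain circuit of $\OO(\sqrt\kappa)$ walk steps maps $v(0)$ to $v(1)$.
Then we insert the complex power
\begin{align*}
  v = \sqrt\mu\,\bigl(e^{-\beta H}/Z(\beta)\bigr)^{1/2+\ii\theta}.
\end{align*}
The circuit only needs the unnormalized phases $e^{-\ii\theta\beta H}$, but its output carries the factor $e^{\ii\theta F}$.
Phase estimation with $\theta\lesssim1/\eps$ reveals $F$.

This approach has the following features:
\begin{itemize}
  \item \emph{No adaptivity:}
    The schedule depends only on $h/q$. The algorithm starts from one copy of the state $\sqrt\mu$ and measures only at the end.
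  \item \emph{No spectral gap in the error bound:}
    The cost is determined by the norm of the flux, that is, by the autocorrelation of the energy along the schedule.
    The gap serves only to bound this quantity.
  \item \emph{Optimality:}
    There are no intermediate stages whose errors would have to be reduced. The bound~\eqref{eq:main} is sharp up to a constant factor.
\end{itemize}
One point of the model should be stressed. We call the walk with the temperature in superposition,
while the algorithms of~\cite{WCNA,Montanaro,HarrowWei,AHNTW,CH} need only classical temperatures.
For explicit chains, such as Metropolis or Glauber dynamics, this adds only some arithmetic to each step, cf.~Section~\ref{sec:prelim}.
The lower bound holds in both models.

In Section~\ref{sec:ls} we construct the circuit and bound its error by the least-squares functional.
Section~\ref{sec:pf} contains the upper bounds (Theorems~\ref{thm:action} and~\ref{thm:gap}) and the lower bound (Theorem~\ref{thm:lower}).
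Section~\ref{sec:ex} treats two examples.

Several further ingredients come from earlier work.
Our circuit is a transducer in the sense of~\cite{BJY}, and we run it by the reuse scheme given there.
Transducers with a time register were used for Hamiltonian simulation in~\cite{CGWZ}, and a factorization as in Lemma~\ref{lem:gates} is given in~\cite{CGJLWZ}.
For a time-independent generator, the relation between $\kappa$ and $\sqrt\kappa$ is known as fast-forwarding~\cite{ApersSarlette,JMZ}.
Following a path of stationary states is the principle of quantum simulated annealing~\cite{SBBK,BKS}.
The factor $e^{\ii\theta F}$ may be read as a geometric phase~\cite{Berry} which carries out thermodynamic integration~\cite{GelmanMeng};
for the use of complex phases in mean estimation see~\cite{KO}.
The action in Theorem~\ref{thm:action} is a discrete form of the one in~\cite{SivakCrooks}.
Fixed geometric schedules are used in the classical algorithms of~\cite{BSVV,LYZ}.

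\section{Gibbs measures and quantum walks}\label{sec:prelim}
We assume that $\mu>0$, $1\le q\le h$, and $\eps,\delta\in(0,1]$.
The notation $\lesssim$ hides absolute constants, and $|\cdot|$ is the Euclidean norm.
Expectation, variance and scalar product with respect to $\pi_\beta$ are denoted by $\EE_\beta$, $\Var_\beta$, and $\langle\cdot,\cdot\rangle_\beta$.
Differentiation gives
\begin{align}\label{eq:cumulants}
  \frac{d}{d\beta}\log Z=-\EE_\beta H,\quad
  \frac{d}{d\beta}\EE_\beta H=-\Var_\beta H,\quad
  \frac{d}{d\beta}\Var_\beta H=-\EE_\beta(H-\EE_\beta H)^3 .
\end{align}
Each $P_\beta$ is irreducible and reversible with respect to $\pi_\beta$. We do not assume any continuity of $\beta\mapsto P_\beta$.
The operator $I-P_\beta$ is invertible on functions with mean zero, and its smallest eigenvalue there is the spectral gap. We set
\begin{align*}
  V(\beta):=\bigl\langle H-\EE_\beta H,\,(I-P_\beta)^{-1}(H-\EE_\beta H)\bigr\rangle_\beta .
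\end{align*}
The asymptotic variance of the ergodic averages of $H$ is $2V(\beta)-\Var_\beta H$.
If the gap is at least $\delta$, then $V(\beta)\le\delta^{-1}\Var_\beta H$.

Fix $o\in\Omega$, and identify $\HH:=\C^\Omega$ with the subspace $\C^\Omega\otimes\ket o$ of $\KK:=\C^\Omega\otimes\C^\Omega$.
Let $E$ be the orthogonal projection onto $\HH$.
As in~\cite{Szegedy}, the chain is given by a unitary $U_\beta$ on $\KK$ with
\begin{align}\label{eq:oracle}
  U_\beta\ket{x,o}=\sum_{y\in\Omega}\sqrt{P_\beta(x,y)}\,\ket{x,y}.
\end{align}
A \emph{walk step} is one application of $\sum_k\ket k\bra k\otimes U_{\beta_k}$ or its inverse, possibly controlled,
where $(\beta_k)$ is a finite list chosen by the algorithm.
In the usual implementations of~\eqref{eq:oracle}, the transition probabilities are computed reversibly from $\beta$ and $x$ and then control rotations.
Such a circuit performs a walk step if $\beta$ is read from a register.
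We can also evaluate $H$ in superposition. Two evaluations suffice to apply the phase $e^{\ii sH(x)}$, where $s$ may depend on other registers.
Phases and one-qubit gates are taken to be exact.

Let $\mathrm{Sw}$ exchange the two factors of $\KK$. The orthogonal projection
\begin{align*}
  \Pi_\beta:=\tfrac12\bigl(I-U_\beta^*\,\mathrm{Sw}\,U_\beta\bigr)
\end{align*}
acts on $\HH$ as a gradient, in the following well-known sense.
\begin{lemma}\label{lem:grad}
  For $w:\Omega\to\C$ we have
  \begin{align*}
    E\Pi_\beta(\sqrt{\pi_\beta}\,w)=\tfrac12\sqrt{\pi_\beta}\,(I-P_\beta)w,\qquad
    |\Pi_\beta(\sqrt{\pi_\beta}\,w)|^2=\tfrac12\langle w,(I-P_\beta)w\rangle_\beta .
  \end{align*}
  In particular, $\Pi_\beta\sqrt{\pi_\beta}=0$.
\end{lemma}
\begin{proof}
  We omit the index $\beta$. By~\eqref{eq:oracle} and reversibility,
  \begin{align*}
    \bra{x,o}U^*\,\mathrm{Sw}\,U(\sqrt\pi\,w)=\sum_y\sqrt{P(x,y)P(y,x)\pi(y)}\,w(y)=\sqrt{\pi(x)}\,(Pw)(x).
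  \end{align*}
  This is the first identity. The second one follows by taking the scalar product with $\sqrt\pi\,w$.
\end{proof}
We will also use the standard result on phase estimation, cf.~\cite[Thm.~11]{BHMT}.
\begin{proposition}\label{prop:pe}
  Apply the inverse Fourier transform to $N^{-1/2}\sum_{y=0}^{N-1}e^{2\pi\ii y\omega}\ket y$ and measure.
  With probability at least $8/\pi^2$, the outcome $\tilde y$ satisfies $\operatorname{dist}(\tilde y/N-\omega,\mathbb Z)\le1/N$.
\end{proposition}
Finally, recall that the probabilities of an event in two pure states differ by at most the Euclidean distance of the states.

\section{Least-squares bound for a quantum circuit}\label{sec:ls}
Let $T$ and $K$ be powers of two, $\eta\in(0,1]$, and
\begin{align*}
  \tau:=1/T,\qquad \lambda:=\eta^2K,\qquad \kappa:=\lambda K=\eta^2K^2 .
\end{align*}
Let $Q_1,\dots,Q_T$ be arbitrary orthogonal projections on $\KK$. We define $D_k:=Q_k|_\HH$, so that $D_k^*=EQ_k$.
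For $v=(v_0,\dots,v_T)\in\HH^{T+1}$ and $k=1,\dots,T$ we write
\begin{align*}
  \partial v_k:=(v_k-v_{k-1})/\tau,\qquad \bar v_k:=(v_k+v_{k-1})/2 .
\end{align*}
The operators $Q$, $D$, $D^*$, and $E$ act on sequences componentwise.
On $\KK^T$ we use, besides the Euclidean norm, the space-time scalar product $(\sigma,\psi):=\tau\sum_{k}\langle\sigma_k,\psi_k\rangle$ with norm $\|\cdot\|$.
The Crank--Nicolson scheme for the heat equation $\partial_tv=-\kappa D^*Dv$ is equivalent to the first-order system
$\partial v+D^*\psi=0$, $\psi=\kappa D\bar v$. Its least-squares functional is
\begin{align}\label{eq:j}
  j(v,\psi):=\eta^{-2}\|\partial v+D^*\psi\|^2+\kappa^{-1}\|\psi-\kappa D\bar v\|^2,
  \qquad (v,\psi)\in\HH^{T+1}\times\KK^T .
\end{align}

We first observe that the balance law can be expressed by a unitary which does not involve the $Q_k$.
Let $s:=\sqrt{\lambda\tau/2}$ and $\alpha:=2\arctan s$.
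On $\HH\oplus\KK^T$, with elements $(u;b_1,\dots,b_T)$, let $G_k$ be the rotation
\begin{align*}
  (u,\,Eb_k)\mapsto(\cos\alpha\;u-\sin\alpha\;Eb_k,\ \sin\alpha\;u+\cos\alpha\;Eb_k),
\end{align*}
which leaves $(I-E)b_k$ and the other components unchanged. Set $W:=G_T\cdots G_1$.
\begin{lemma}\label{lem:sweep}
  Let $(v,\sigma)\in\HH^{T+1}\times\KK^T$ satisfy $\partial v+E\sigma=0$, and define
  \begin{align*}
    a:=c\,(\sigma+\lambda\bar v),\qquad b:=c\,(\sigma-\lambda\bar v),\qquad c:=\sqrt{\tau/(2\lambda)} .
  \end{align*}
  Then $W(v_0;b)=(v_T;a)$.
\end{lemma}
\begin{proof}
  Since $c\lambda=s$ and $2sc=\tau$, we have
  \begin{align*}
    a_k-b_k=s(v_k+v_{k-1}),\qquad sE(a_k+b_k)=v_{k-1}-v_k .
  \end{align*}
  The first equation shows $(I-E)a_k=(I-E)b_k$. Solving both equations for $v_k$ and $Ea_k$ gives
  \begin{align*}
    v_k=\frac{1-s^2}{1+s^2}\,v_{k-1}-\frac{2s}{1+s^2}\,Eb_k,\qquad
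    Ea_k=\frac{2s}{1+s^2}\,v_{k-1}+\frac{1-s^2}{1+s^2}\,Eb_k .
  \end{align*}
  The two fractions are $\cos\alpha$ and $\sin\alpha$. Hence $G_k$ maps $(v_{k-1},b_k)$ to $(v_k,a_k)$, and the claim follows by induction on $k$.
\end{proof}

Next, let $R:=2Q-I$ on $\KK^T$ and $S:=(I\oplus R)W$.
On the space $\HH^K\oplus\KK^T$, let $S_p$ act as $S$ on the $p$-th copy of $\HH$ together with $\KK^T$, and as the identity on the other copies.
Our circuit and the embedding of its input are
\begin{align*}
  \CC:=S_K\cdots S_1,\qquad \iota u:=K^{-1/2}(u,\dots,u;0)\quad\text{for }u\in\HH .
\end{align*}
We regard $\HH^K\oplus\KK^T$ as a subspace of $\C^{K+T}\otimes\KK$.
The first factor is a clock register. It consists of a flag qubit and the binary digits of $p-1$ or $k-1$, respectively.
Thus $\iota u$ is the product of $u$ and a fixed clock state, which is prepared by Hadamard gates.
Later $T$ will be much larger than $K$, and the following lemma shows that this is harmless.
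\begin{lemma}\label{lem:gates}
  The circuit $\CC$ can be realized with $K$ controlled applications of $\sum_k\ket k\bra k\otimes(2Q_k-I)$ and
  $\OO\bigl(K(\log^2(2KT)+\log\#\Omega)\bigr)$ further one- and two-qubit gates.
\end{lemma}
\begin{proof}
  Only $W$ has to be considered. Conditioned on the last register being $\ket o$, it acts on the clock as
  $W_T(\alpha)=G_T(\alpha)\cdots G_1(\alpha)$.
  Here $G_k(\alpha)$ is the rotation by $\alpha$ in the plane spanned by $e_0$ and $e_k$, and $e_0$ stands for the current copy $p$.
  By Euler's decomposition of $SO(3)$,
  \begin{align*}
    G_{2k}(\alpha)G_{2k-1}(\alpha)=Y_k\,G_{2k-1}(\alpha')\,X_k
  \end{align*}
  with rotations $X_k,Y_k$ in the plane spanned by $e_{2k-1}$ and $e_{2k}$. The three angles do not depend on $k$.
  Since $X_k$ and $Y_k$ commute with all factors belonging to other values of $k$, we obtain
  \begin{align*}
    W_T(\alpha)=\Bigl(\prod_kY_k\Bigr)\,W_{T/2}(\alpha')\,\Bigl(\prod_kX_k\Bigr),
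  \end{align*}
  where the middle factor acts on $e_0$ and the $e_k$ with odd $k$.
  Each outer product is one rotation of the lowest clock digit, controlled on the flag.
  By recursion, $W$ consists of $2\log_2T$ multiply controlled one-qubit gates and one rotation of two basis states.
  Each of these takes $\OO(\log(2KT))$ elementary gates, and the test for $\ket o$ takes $\OO(\log\#\Omega)$.
\end{proof}

We can now prove the main result of this section. The circuit does not depend on the trial pair, which therefore need not be computable.
\begin{theorem}\label{thm:ls}
  For all $(v,\psi)\in\HH^{T+1}\times\KK^T$ with $|v_0|=\dots=|v_T|=1$ we have
  \begin{align*}
    |\CC\iota v_0-\iota v_T|^2\le8\eta^2+16\,j(v,\psi).
  \end{align*}
\end{theorem}
\begin{proof}
  Let $f:=\partial v+D^*\psi\in\HH^T$ and $\sigma:=Q\psi-f$. Then $\partial v+E\sigma=0$. Moreover,
  \begin{align}\label{eq:energy}
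    \|\bar v\|\le1,\qquad\|(I-Q)\sigma\|\le\|f\|,\qquad
    \re(\sigma,\bar v)=-\re(\partial v,\bar v)=\frac{|v_0|^2-|v_T|^2}{2}=0 .
  \end{align}
  Define $a$ and $b$ as in Lemma~\ref{lem:sweep}. Then $S(v_0;b)=(v_T;b+r)$ with
  \begin{align*}
    r:=Ra-b=2c\,\bigl(\lambda Q\bar v-(I-Q)\sigma\bigr).
  \end{align*}
  The two terms of $r$ are orthogonal. Using this and~\eqref{eq:energy}, we find
  \begin{align}\label{eq:br}
    |r|^2\le2\lambda\|Q\bar v\|^2+\frac2\lambda\|f\|^2,\qquad
    |b|^2\le\frac{\|\sigma\|^2}{2\lambda}+\frac\lambda2 .
  \end{align}
  For $p=0,\dots,K$ let $\xi_p:=K^{-1/2}(v_T,\dots,v_T,v_0,\dots,v_0;b)$, where $v_T$ occurs $p$ times. Then
  \begin{align*}
    |S_p\xi_{p-1}-\xi_p|=K^{-1/2}|r|,\qquad|\xi_0-\iota v_0|=|\xi_K-\iota v_T|=K^{-1/2}|b| .
  \end{align*}
  As the $S_p$ are unitary, $|\CC\iota v_0-\iota v_T|\le2K^{-1/2}|b|+K^{1/2}|r|$.
  We square, insert~\eqref{eq:br}, and use $\lambda K=\kappa$ and $\lambda/K=\eta^2$ to obtain
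  \begin{align}\label{eq:err}
    |\CC\iota v_0-\iota v_T|^2\le\frac8K|b|^2+2K|r|^2
    \le4\Bigl(\eta^2+\kappa^{-1}\|\sigma\|^2+\kappa\|Q\bar v\|^2+\eta^{-2}\|f\|^2\Bigr).
  \end{align}
  It remains to bound the two middle terms. We write
  \begin{align*}
    \kappa^{-1}\|\sigma\|^2+\kappa\|Q\bar v\|^2=\kappa^{-1}\|\sigma-\kappa Q\bar v\|^2+2\re(\sigma,Q\bar v).
  \end{align*}
  By~\eqref{eq:energy},
  \begin{align*}
    2\re(\sigma,Q\bar v)=-2\re((I-Q)\sigma,\bar v)\le2\|f\|\le\eta^2+\eta^{-2}\|f\|^2 .
  \end{align*}
  Furthermore, $\sigma-\kappa Q\bar v=Q(\psi-\kappa D\bar v)-f$ and $\kappa\ge\eta^2$, so that
  \begin{align*}
    \kappa^{-1}\|\sigma-\kappa Q\bar v\|^2\le2\kappa^{-1}\|\psi-\kappa D\bar v\|^2+2\eta^{-2}\|f\|^2 .
  \end{align*}
  Hence the bracket in~\eqref{eq:err} is at most $2\eta^2+4j(v,\psi)$.
\end{proof}

\section{Estimation of the partition function}\label{sec:pf}
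We say that an algorithm \emph{estimates $F$} if its output $\widetilde F$ satisfies $|\widetilde F-F|\le\eps$ with probability at least $2/3$.
As usual, taking the median of several runs makes the failure probability exponentially small.

\subsection{Upper bounds}
A \emph{schedule} is a $C^2$ function $\beta:[0,1]\to[0,1]$ with $\beta(0)=0$ and $\beta(1)=1$. Let $M\ge1$ satisfy
\begin{align}\label{eq:M}
  h|\beta'|\le M,\qquad h|\beta''|\le M^2 .
\end{align}
With $t_k:=k\tau$ and $\beta_k:=\beta(t_k)$, the \emph{action} of the schedule is
\begin{align*}
  \Aa_T:=\tau\sum_{k=1}^T\beta'(t_k)^2\,V(\beta_k).
\end{align*}
In view of Theorem~\ref{thm:ls}, we have to choose the projections $Q_k$ and to exhibit one trial pair with a small functional.

\subsubsection{Complex powers of the Gibbs density}
For $\theta\in\R$ let $z:=\frac12+\ii\theta$ and
\begin{align*}
  g(t):=-\beta(t)H-\log Z(\beta(t)),\qquad\phi(t):=\sqrt\mu\,e^{zg(t)}\in\HH .
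\end{align*}
Then $|\phi(t)|=1$ for all $t$, and
\begin{align}\label{eq:ends}
  \phi(0)=\sqrt\mu,\qquad\phi(1)=e^{\ii\theta F}\,e^{-\ii\theta H}\sqrt{\pi_1}.
\end{align}
We choose
\begin{align}\label{eq:Q}
  Q_k:=\Phi_k\Pi_{\beta_k}\Phi_k^*,\qquad\Phi_k:=e^{-\ii\theta\beta_kH}\otimes I .
\end{align}
These projections do not involve $Z$.
One application of $\sum_k\ket k\bra k\otimes(2Q_k-I)$ takes two walk steps and four evaluations of $H$,
even if $\theta$ is read from a quantum register.
\begin{lemma}\label{lem:trial}
  Let $v_k:=\phi(t_k)$. There is $\psi\in\KK^T$ with
  \begin{align*}
    j(v,\psi)\le\frac{4|z|^2\Aa_T}{\kappa}+\tau^2\Bigl(\frac{7|z|^4M^4}{\eta^2}+\frac{\kappa|z|^2M^2}{2}\Bigr).
  \end{align*}
\end{lemma}
\begin{proof}
  By~\eqref{eq:cumulants},
  \begin{align*}
    g'=-\beta'\,(H-\EE_\beta H),\qquad g''=-\beta''\,(H-\EE_\beta H)-(\beta')^2\Var_\beta H .
  \end{align*}
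  According to~\eqref{eq:M}, these functions are bounded pointwise by $M$ and $2M^2$.
  We have $\phi'=zg'\phi$ and $\phi''=(zg''+z^2(g')^2)\phi$. Since $|z|\ge1/2$, it follows that
  \begin{align}\label{eq:der}
    |\phi'|\le|z|M,\qquad|\phi''|\le5|z|^2M^2 .
  \end{align}
  Note that $v_k=\omega_k\Phi_k\sqrt{\pi_{\beta_k}}$ with the unimodular number $\omega_k:=Z(\beta_k)^{-\ii\theta}$.
  Thus $Q_kv_k=0$ by Lemma~\ref{lem:grad}, and
  \begin{align}\label{eq:Dv}
    |D_k\bar v_k|=\tfrac12|Q_k(v_{k-1}-v_k)|\le\tfrac12\tau|z|M .
  \end{align}
  The function $g'(t_k)$ has mean zero with respect to $\pi_{\beta_k}$. Hence the equation $(I-P_{\beta_k})w_k=g'(t_k)$ has a solution. Define the flux
  \begin{align*}
    \psi_k:=-2z\,\omega_k\,\Phi_k\Pi_{\beta_k}(\sqrt{\pi_{\beta_k}}\,w_k).
  \end{align*}
  Then $Q_k\psi_k=\psi_k$. As $\Phi_k$ commutes with $E$, Lemma~\ref{lem:grad} gives
  \begin{align*}
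    D_k^*\psi_k=-z\,g'(t_k)\,v_k=-\phi'(t_k),\qquad|\psi_k|^2=2|z|^2\beta'(t_k)^2V(\beta_k).
  \end{align*}
  By Taylor's formula and~\eqref{eq:der}, $|\partial v_k+D_k^*\psi_k|\le\frac52\tau|z|^2M^2$. This bounds the first term of~\eqref{eq:j}.
  The second term is at most $2\kappa^{-1}\|\psi\|^2+2\kappa\|D\bar v\|^2$, and we conclude with $\|\psi\|^2=2|z|^2\Aa_T$ and~\eqref{eq:Dv}.
\end{proof}

\subsubsection{Cost in terms of the action}
For a number $A\ge1$ we fix the parameters as follows. Let $\eta:=1/100$ and $\Theta:=14/\eps$.
Let $K$ be the smallest power of two with $K\ge2\Theta\sqrt A/\eta^2$, and let $T$ be any power of two with
\begin{align}\label{eq:T}
  T\ge3\Theta^2M^2/\eta^2+K\Theta M .
\end{align}
\begin{theorem}\label{thm:action}
  Suppose that $F\le q$ and $\Aa_T\le A$.
  Then $F$ can be estimated from one copy of $\sqrt\mu$ with $\OO(\sqrt A/\eps)$ walk steps and evaluations of $H$.
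\end{theorem}
\begin{proof}
  Let $N$ be the smallest power of two with $N\ge4q/\eps$, and let $\theta_y:=2\pi y/(4q)$ for $y=0,\dots,N-1$.
  Denote by $\CC_y$ the circuit of Section~\ref{sec:ls} for the projections~\eqref{eq:Q} with $\theta=\theta_y$.
  The algorithm consists of four steps.
  \begin{enumerate}
    \item Prepare $N^{-1/2}\sum_y\ket y\otimes\iota\sqrt\mu$.
    \item Controlled on $y$, apply $\CC_y$ and then $e^{\ii\theta_yH}$.
    \item Apply the inverse Fourier transform to the first register and measure it, with outcome $\tilde y$.
    \item Return the number $\widetilde F\in[-q,3q)$ which is congruent to $4q\tilde y/N$ modulo $4q$.
  \end{enumerate}
  The index $y$ enters $\CC_y$ only through the phases $\Phi_k$.
  Therefore the algorithm uses $2K=\OO(\sqrt A/\eps)$ walk steps and $4K+2$ evaluations of $H$.

  Since $N\le8q/\eps$, we have $0\le\theta_y\le4\pi/\eps$, and so $|z|\le\Theta$ for every $y$.
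  By $\kappa=\eta^2K^2$, the choice of $K$, and~\eqref{eq:T}, each of the three terms in Lemma~\ref{lem:trial} is at most $\eta^2$.
  Theorem~\ref{thm:ls} and~\eqref{eq:ends} now give
  \begin{align*}
    \bigl|e^{\ii\theta_yH}\CC_y\iota\sqrt\mu-e^{\ii\theta_yF}\iota\sqrt{\pi_1}\bigr|\le\sqrt{56}\,\eta\le0.08\qquad\text{for all }y .
  \end{align*}
  The branches for different $y$ are orthogonal. Hence the state after the second step is within distance $0.08$ of
  \begin{align*}
    \Bigl(N^{-1/2}\sum_ye^{2\pi\ii yF/(4q)}\ket y\Bigr)\otimes\iota\sqrt{\pi_1}.
  \end{align*}
  By Proposition~\ref{prop:pe}, with probability at least $8/\pi^2-0.08>0.73$, the numbers $\widetilde F$ and $F$ differ by at most $4q/N\le\eps$ modulo $4q$.
  As $[F-\eps,F+\eps]\subset[-q,3q)$, this implies $|\widetilde F-F|\le\eps$.
\end{proof}
Slow modes of the chains which are orthogonal to the energy, for instance by symmetry, do not contribute to $\Aa_T$.
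Theorem~\ref{thm:action} is not affected by them, however small they make the gap.

\subsubsection{Cost in terms of the spectral gap}
We now use the schedule
\begin{align}\label{eq:schedule}
  \beta(t):=\frac qh\bigl(e^{\ell t}-1\bigr),\qquad\ell=\log(1+h/q).
\end{align}
It satisfies $\beta'=\ell(\beta+q/h)\le2\ell$ and $\beta''=\ell\beta'$, so that~\eqref{eq:M} holds with $M:=2\ell h$.
\begin{lemma}\label{lem:schedule}
  Suppose that $F\le q$ and that every $P_\beta$ has spectral gap at least $\delta$.
  If $T\ge3M^3$, then the schedule~\eqref{eq:schedule} has action $\Aa_T\le3q\ell/\delta$.
\end{lemma}
\begin{proof}
  Let $\rho(t):=\beta'(t)^2\Var_{\beta(t)}H$, so that $\Aa_T\le\delta^{-1}\tau\sum_k\rho(t_k)$.
  A substitution, an integration by parts, and~\eqref{eq:cumulants} show that
  \begin{align*}
    \int_0^1\rho\,dt=\ell\int_0^1\Bigl(\beta+\frac qh\Bigr)\Var_\beta H\,d\beta
    \le\ell\Bigl(\frac qh\,\EE_0H+\int_0^1\EE_\beta H\,d\beta\Bigr)\le\ell(q+F)\le2q\ell .
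  \end{align*}
  By~\eqref{eq:cumulants} and~\eqref{eq:M}, $|\rho'|\le2|\beta'\beta''|h^2+|\beta'|^3h^3\le3M^3$.
  Hence the Riemann sum exceeds the integral by at most $3M^3\tau/2\le1/2\le q\ell$.
\end{proof}
This yields our main result.
\begin{theorem}\label{thm:gap}
  Suppose that $F\le q$ and that every $P_\beta$ has spectral gap at least $\delta$.
  Then $F$ can be estimated from one copy of $\sqrt\mu$ with
  \begin{align*}
    \OO\Bigl(\frac1\eps\sqrt{\frac{q\log(1+h/q)}{\delta}}\Bigr)
  \end{align*}
  walk steps and evaluations of $H$.
\end{theorem}
\begin{proof}
  Let $A:=3q\ell/\delta\ge1$, and let $T$ be the smallest power of two which satisfies~\eqref{eq:T} and $T\ge3M^3$.
  Apply Lemma~\ref{lem:schedule} and Theorem~\ref{thm:action}.
\end{proof}
Here $\log(KTN)\lesssim\log(2h/(\eps\delta))$.
By Lemma~\ref{lem:gates}, the additional work per walk step consists of $\OO(\log^2(2h/(\eps\delta))+\log\#\Omega)$ gates
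and the arithmetic for $\beta_k$ and $\theta_y\beta_kH(x)$.

\subsection{Lower bound}
We construct two instances with the same energy whose free energies differ by $3\eps$, while their Gibbs measures are close at every temperature.
This is the strategy of the classical lower bound in~\cite{Kolmogorov}, and we combine it with the hybrid argument of~\cite{BBBV}.
The reference measure $\mu$ is part of the unknown input.

Assume that $\eps\le1/8$ and $q\ge20\lceil\ell\rceil$. Set $m:=\lceil\ell\rceil$ and $d:=\lfloor q/(20m)\rfloor$, so that
\begin{align}\label{eq:dm}
  q/40\le dm\le q/20 .
\end{align}
On $\Omega:=\{0,\dots,m\}^d$ we write $\Sigma(x):=x_1+\dots+x_d$ and define
\begin{align*}
  H(x):=5\sum_{k=1}^d(2^{x_k}-1),\qquad X:=\min\Bigl\{1,\frac{4\Sigma}{dm}\Bigr\},\qquad
  \mu\propto2^{\Sigma},\qquad\hat\mu\propto\mu\,e^{\gamma X},
\end{align*}
where $\gamma:=8\eps\le1$. Quantities which belong to $\hat\mu$ carry a hat. Expectations and variances refer to the instance $\mu$.
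\begin{lemma}\label{lem:far}
  We have $0\le H\le h$ and $F+3\eps\le\hat F\le q$.
\end{lemma}
\begin{proof}
  Since $2^m\le2e^\ell\le4h/q$ and $d\le q/20$, we have $H\le5d\,2^m\le h$. From the definitions,
  \begin{align*}
    \hat F-F=\log\EE_0e^{\gamma X}-\log\EE_1e^{\gamma X}.
  \end{align*}
  In particular $\hat F\le F+1$. As $H(0)=0$, we have $F\le-\log\mu(0)=d\log(2^{m+1}-1)\le2dm\le q/10$. Hence $\hat F\le q$.

  Under each $\pi_\beta$ the coordinates are independent and identically distributed.
  For $\beta=0$ their weights are increasing, so that $\EE_0X\ge\EE_0\Sigma/(dm)\ge1/2$.
  For $\beta=1$ we have $\EE_1x_1\le\sum_{\nu\ge1}\nu(2e^{-5})^\nu\le1/64$, so that $\EE_1X\le1/16$.
  Jensen's inequality and $e^{\gamma X}\le1+2\gamma X$ now give $\hat F-F\ge\gamma/2-\gamma/8=3\eps$.
\end{proof}
\begin{lemma}\label{lem:close}
  We have
  \begin{align*}
    \sup_{0\le\beta\le1}\bigl|\sqrt{\pi_\beta}-\sqrt{\hat\pi_\beta}\bigr|\lesssim\frac{\eps}{\sqrt{q\ell}},\qquad
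    \bigl|\sqrt\mu-\sqrt{\hat\mu}\bigr|\le12\,\eps\,e^{-q/400}.
  \end{align*}
\end{lemma}
\begin{proof}
  Let $Y:=e^{\gamma X/2}\ge1$. The scalar product of $\sqrt{\pi_\beta}$ and $\sqrt{\hat\pi_\beta}$ is
  $\chi:=\EE_\beta Y/(\EE_\beta Y^2)^{1/2}\in[0,1]$.
  Since $Y$ is a $\gamma$-Lipschitz function of $X\in[0,1]$,
  \begin{align}\label{eq:hell}
    \bigl|\sqrt{\pi_\beta}-\sqrt{\hat\pi_\beta}\bigr|^2\le2(1-\chi^2)\le2\Var_\beta Y\le2\gamma^2\Var_\beta X .
  \end{align}
  The probabilities $p_\nu:=\pi_\beta(x_1=\nu)$ satisfy $p_{\nu+1}/p_\nu=2\exp(-5\beta2^\nu)$.
  Let $\nu_*$ be the smallest $\nu\in\{0,\dots,m\}$ with $5\beta2^\nu\ge1/2$, and $\nu_*:=m$ if there is none.
  The ratio is at least $6/5$ for $\nu<\nu_*$, at most $2$ for $\nu=\nu_*$, and at most $5/6$ for $\nu>\nu_*$.
  Hence $p_\nu\le3(5/6)^{|\nu-\nu_*|}$, and $\Var_\beta x_1\lesssim1$. With~\eqref{eq:dm} we obtain
  \begin{align*}
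    \Var_\beta X\le\frac{16}{(dm)^2}\Var_\beta\Sigma\lesssim\frac1{dm^2}\lesssim\frac1{q\ell},
  \end{align*}
  which proves the first estimate.

  Induction on $m$ shows $(m+1)/(2^{m+1}-1)\le(2/3)^m$. Therefore, by Markov's inequality,
  \begin{align*}
    \Var_0X\le\mu(X<1)\le2^{dm/4}\,\EE_02^{-\Sigma}=2^{dm/4}\Bigl(\frac{m+1}{2^{m+1}-1}\Bigr)^d\le\Bigl(\frac45\Bigr)^{dm}\le e^{-q/200}.
  \end{align*}
  The second estimate follows from~\eqref{eq:hell} with $\beta=0$.
\end{proof}
In the next theorem, the algorithm may evaluate $H$ for free.
It may also call a unitary which prepares $\sqrt\mu$, or its inverse, exponentially often.
\begin{theorem}\label{thm:lower}
  Let $\eps\le1/72$ and $20\lceil\log(1+h/q)\rceil\le q\le h$.
  Suppose that an algorithm estimates $F$ for all instances with $0\le H\le h$, $F\le q$, and spectral gaps at least $\delta$,
  and for all oracles which represent them.
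  Suppose that it uses at most $K$ walk steps and at most $e^{q/400}/(72\eps)$ calls to the preparation of $\sqrt\mu$. Then
  \begin{align*}
    K\gtrsim\frac1\eps\sqrt{\frac{q\log(1+h/q)}{\delta}} .
  \end{align*}
\end{theorem}
\begin{proof}
  We equip the instance $\mu$ with the chains
  \begin{align*}
    P_\beta(x,y):=(1-\delta)\mathbf 1_{x=y}+\delta\,\pi_\beta(y),
  \end{align*}
  and define $\hat P_\beta$ in the same way. These chains are reversible and have gap $\delta$.
  By Lemma~\ref{lem:far}, both instances are admissible.
  From $|\sqrt{c+s}-\sqrt{c+t}|\le|\sqrt s-\sqrt t|$ for $c,s,t\ge0$ we obtain
  \begin{align*}
    \Bigl|\sqrt{P_\beta(x,\cdot)}-\sqrt{\hat P_\beta(x,\cdot)}\Bigr|\le\sqrt\delta\,\bigl|\sqrt{\pi_\beta}-\sqrt{\hat\pi_\beta}\bigr| .
  \end{align*}
  For real unit vectors $u$ and $\hat u$, the plane rotation which maps $u$ to $\hat u$ has distance $|u-\hat u|$ from the identity in operator norm.
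  Fix oracles $U_\beta$ for the first instance, and let $\hat U_\beta$ be $U_\beta$ followed by these rotations of the second register, controlled on $x$.
  Choose the two preparation unitaries in the same way.
  By Lemma~\ref{lem:close}, the walk steps of the two instances differ by at most $C\eps\sqrt{\delta/(q\ell)}$ with an absolute constant $C$,
  and the preparations by at most $12\eps e^{-q/400}$. The oracles for $H$ coincide.

  We defer all measurements and exchange the oracle calls one by one. This shows that the two final states have distance at most
  \begin{align*}
    \frac16+CK\eps\sqrt{\frac{\delta}{q\ell}} .
  \end{align*}
  On the other hand, $\hat F-F\ge3\eps$. Hence the event $|\widetilde F-F|\le\eps$ has probability at least $2/3$ for the first instance
  and at most $1/3$ for the second. The distance is therefore at least $1/3$, and the claim follows.
\end{proof}
Theorem~\ref{thm:lower} concerns the black-box problem. It does not exclude faster algorithms for a known reference measure or for a particular model.

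\section{Examples}\label{sec:ex}
In both examples $\mu$ is the uniform distribution, so that the initial state is the uniform superposition.

\subsection{Approximate counting}
This is the setting of~\cite{SVV,Montanaro,HarrowWei,CH}. Let $\#\Omega\ge2$ and $H_0:\Omega\to\{0,\dots,n\}$ with $n\ge1$.
We want to compute the number $N_0\ge1$ of zeros of $H_0$ up to a factor $e^{\pm\eps}$.
For every inverse temperature, a reversible chain with gap at least $\delta$ is available for the Gibbs measure of $H_0$.

We may assume $\eps\ge1/(4\#\Omega)$, since this accuracy already determines the integer $N_0$.
Let $q:=\log(2\#\Omega/\eps)$, $H:=qH_0$, and $h:=qn$. Then
\begin{align*}
  N_0\le\#\Omega\cdot Z(1)\le N_0+\eps/2,\qquad F\le\log\#\Omega\le q\lesssim\log\#\Omega .
\end{align*}
Hence it suffices to estimate $F$ with error $\eps/2$. By Theorem~\ref{thm:gap}, this takes
\begin{align*}
  \OO\Bigl(\frac1\eps\sqrt{\frac{\log\#\Omega\,\log(1+n)}{\delta}}\Bigr)
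\end{align*}
walk steps. The bound of~\cite{CH} is $\widetilde\OO\bigl((\log\#\Omega)^{3/4}/(\eps\sqrt\delta)\bigr)$.
For $\delta=1$, our bound is the square root of the classical sample complexity $\OO(\eps^{-2}\log\#\Omega\,\log(1+n))$ of~\cite{Kolmogorov}.

\subsection{The Ising model}
Consider a graph with $n$ vertices, edge set $\mathcal E$, and maximal degree at most $\Delta$.
Fix $J>0$ with $(\Delta-1)\tanh J<1$. Constants may now depend on $\Delta$ and $J$.
On $\Omega=\{\pm1\}^n$ let $H(x)$ be $2J$ times the number of edges whose endpoints have different spins. Then
\begin{align*}
  \sum_{x\in\Omega}\exp\Bigl(J\sum_{\{u,v\}\in\mathcal E}x_ux_v\Bigr)=2^ne^{J\#\mathcal E}Z(1),
\end{align*}
and we can take $h=q=\max\{1,J\Delta n\}$, so that $\ell=\log2$.
By~\cite[Thm.~1]{MosselSly}, the single-site Glauber dynamics has spectral gap at least $c(\Delta,J)/n$, uniformly for all couplings in $[0,J]$.
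Theorem~\ref{thm:gap} therefore yields the partition function up to a factor $e^{\pm\eps}$ with
\begin{align*}
  \OO(n/\eps)
\end{align*}
walk steps. Classical annealing uses $\widetilde\OO(n^2/\eps^2)$ steps~\cite{SVV}, and the previous quantum bound is $\widetilde\OO(n^{5/4}/\eps)$, cf.~\cite{CH}.

No oracle assumption is involved in this example.
The transition probabilities are explicit elementary functions of $\beta$ and the spins.
Computing all angles to $\OO(\log(2n/\eps))$ digits changes the final state by less than $0.05$,
which is within the margin left in the proof of Theorem~\ref{thm:action}.

\end{document}
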